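# Exactly Ramanujan lifts of every graph and every matrix polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be a self-adjoint matrix polynomial over a free group, or over a free product of finite groups and copies of $\mathbb Z$. For every sufficiently large $n$ satisfying a divisibility condition, we construct a permutation representation of degree $n$ in which every nontrivial eigenvalue of $p$ lies in the spectrum of $p$ in the regular representation. There is no error term. For algebraic coefficients the construction takes deterministic polynomial time. In particular, every finite graph has covers of all large degrees whose new eigenvalues lie in the spectrum of its universal cover, and Ramanujan bigraphs in the strong sense exist in every bidegree.

## 1. Introduction

Let $\Gamma$ be a group with regular representation $\lambda$, and let $p\in M_r(\mathbb C\Gamma)$ be self-adjoint. For an action $\sigma$ of $\Gamma$ on $n$ points, let $\sigma^0$ be the representation on functions with sum zero.

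The basic example comes from a finite connected graph $G$. Take one free generator for each edge, and let $p$ be the adjacency matrix with these generators and their inverses as entries. Then $\lambda(p)$ has the spectrum of the universal cover of $G$. An action $\sigma$ is an $n$-sheeted cover, and $\sigma^0(p)$ carries its new eigenvalues.

**Approximate results.** Extending Friedman's theorem [F], Bordenave and Collins [BC] proved that $\operatorname{spec}\sigma^0(p)$ is within $\varepsilon$ of $\operatorname{spec}\lambda(p)$ for random permutations and matchings. O'Donnell and Wu [OW] achieved this in deterministic polynomial time. Later work gives polynomial rates [CGTV], free products of finite groups [BJ], and a local law for random lifts [HX].

**Exact results.** Much less was known with $\varepsilon=0$.

- Arithmetic gives Ramanujan graphs in special degrees [LPS, Ma], and Ramanujan bigraphs in special bidegrees [EFMP].
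- Interlacing families bound the largest new eigenvalue of a suitable cover [MSS, HPS, MO]. The two-sided problem for non-bipartite base graphs was left open in [HPS].
- Huang, McKenzie and Yau [HMY] proved that non-bipartite regular Ramanujan graphs exist in every degree. A recent preprint of OpenAI [OA] constructs them in deterministic polynomial time. Both concern the adjacency operator of a regular graph.

These results do not give two-sided bounds for covers of a general graph, and they do not keep eigenvalues out of the gaps of its universal cover. O'Donnell and Wu ask whether the latter is possible even for biregular graphs [OW, §1.2]. We remove the error for every polynomial.

**Theorem 1.** *Let $\Gamma$ be a free product of finitely many finite groups and copies of $\mathbb Z$. Let $K$ be a finite group containing a copy of each finite factor, and let $p\in M_r(\mathbb C\Gamma)$ be self-adjoint. There is $c_0>0$ such that, for every sufficiently large $n$ divisible by $|K|$, some action $\sigma$ of $\Gamma$ on $n$ points satisfies:*

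*(a) $\operatorname{spec}\sigma^0(p)\subseteq\operatorname{spec}\lambda(p)$;*

*(b) no $g\ne1$ of word length at most $c_0\log n$ has a fixed point.*

*For fixed $p$ with algebraic coefficients, $\sigma$ can be computed deterministically in time polynomial in $n$.*

Finitely many polynomials can be treated at once: shift them far apart and take their direct sum. By (b), finitely supported approximate eigenvectors of $\lambda(p)$ can be transplanted to the finite action. So the two spectra in (a) are also at Hausdorff distance $o(1)$.

**Corollary 2.** *For all large $n$, every finite connected graph has an $n$-sheeted cover of girth $\Omega(\log n)$ whose new eigenvalues all lie in the spectrum of the universal cover.*

This is the basic example above. Hermitian edge weights and real potentials are allowed. Iterating gives an infinite tower of two-sided Ramanujan covers over any graph.

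**Corollary 3.** *Let $2\le c\le d$, and let $n$ be a large multiple of $\operatorname{lcm}(c,d)$. There is a simple $(c,d)$-biregular bipartite graph with $n$ edges whose biadjacency matrix $B$ has all its $n/d-1$ nontrivial singular values in*
$$\big[\sqrt{d-1}-\sqrt{c-1},\ \sqrt{d-1}+\sqrt{c-1}\,\big].$$

*Proof.* Take $\Gamma=\mathbb Z_c*\mathbb Z_d$, with points as edges and orbits of the two factors as vertices. Let $s_c,s_d$ be the sums of the elements of the factors. Then $p=s_ds_cs_d/d+(c+d-2)(1-s_d/d)$ acts as $BB^T$ on the degree-$d$ side, and as the scalar $c+d-2$ on the complement. On the tree, its spectrum consists of the squares of the points of the stated interval [MW]. ∎

**Corollary 4.** *For every matrix polynomial lift graph $\mathfrak X$ of [OW], one can construct in deterministic polynomial time arbitrarily large finite graphs that are covered by $\mathfrak X$ and whose nontrivial spectrum is contained in $\operatorname{spec}\mathfrak X$.*

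This is the case $K=\mathbb Z_2$. As in [OW] and [OA], the algorithm outputs the whole graph; it is not strongly explicit.

**Method.** We reduce (a) to a bound on the number of negative eigenvalues of a matrix $P-W$, where $P$ encodes a matching of half-edges. We choose the matching a few edges at a time, replacing $W$ by a Schur complement. The size of $W$ is governed by a positive map $S$. At a spectral edge $S$ has spectral radius $1$, which is an unstable equilibrium of the process.

A fractional linear substitution lowers this radius to at most $1-b$. The price is a mean of order $b^2$ on the diagonal of $W$. We remove that mean by briefly biasing the choice of edges. The price and the effect of the bias are both proportional to one cubic moment, which we prove is nonzero. This lets a single bias handle all spectral edges at once.

Sequential pairing with inertia-preserving updates, derandomized by a potential as in [R], is also used in [OA], where exactness comes from a later repair by switchings. Our Section 2 builds on linearization and the matrix Ihara–Bass formula as used in [BC], and on the idea of decomposing matrix systems [KS].

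**Notation.** We write $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_1$ for the Frobenius, operator and trace norms, and $n_-$ for the number of negative eigenvalues. We repeatedly use that the inertia of a Hermitian matrix is the sum of the inertias of an invertible principal block and of its Schur complement.

## 2. Reduction to irreducible systems

Conjugating the finite factors by distinct free generators embeds $\Gamma$ in $K*F$, with $F$ a nontrivial free group. This does not change $\operatorname{spec}\lambda(p)$, so assume $\Gamma=K*F$. Let $\mathcal A$ consist of a basis of $F$ and its inverses, and write $\bar a=a^{-1}$.

Actions are on the right, with $(gf)(v)=f(vg)$, and $K$ always acts freely. The *graph* of an action has the $K$-orbits as vertices and the pairs $\{(v,a),(va,\bar a)\}$ as edges. For the regular action it is a tree. Part (b) of Theorem 1 holds if this graph has girth $\Omega(\log n)$.

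Let $V=\bigoplus_{a\in\mathcal A}V_a$ be a finite-dimensional Hilbert space, and put $\mathcal D=\bigoplus_a\operatorname{End}V_a$. For $Z=\sum_{g\in K}Z_gg$ with $Z_g\in\operatorname{End}V$, let $\overline Z\in\mathcal D$ be the block-diagonal part of $Z_1$, and put $\operatorname{tr}Z=\operatorname{tr}Z_1$.

A *system* $(V,J,W)$ consists of an invertible self-adjoint $J$ with $JV_a=V_{\bar a}$ and a self-adjoint $W=\sum_{g\in K}W_gg$ with $\overline W=0$. Define
$$P=\sum_aJ_{a\bar a}\,a,\qquad S(\alpha)=J^{-1}\,\overline{W\alpha W}\,J^{-1}\quad(\alpha\in\mathcal D).$$
An action on $n$ points is *good* for the system if
$$n_-\big(\sigma^0(P-W)\big)\le\tfrac12(n-1)\dim V.$$
The right side equals $n_-(\sigma^0(P))$.

### 2.1 From polynomials to systems

A *pencil* is a self-adjoint element $A=A_0+\sum_aA_aa$, with $A_0\in M_r(\mathbb CK)$ and $A_a\in M_r(\mathbb C)$. For a $\mathbb C^r$-valued function $f$, put $f_v=(f(vg))_{g\in K}$.

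**Lemma 5.** *We have $\lambda(A)\ge0$ if and only if there are a $K$-invariant Hermitian form $\Delta\ge0$ and Hermitian forms $Q_a(x,y)=Q_{\bar a}(y,x)$ with $\min_yQ_a(x,y)=\Delta(x)$, such that in every action*
$$\langle f,Af\rangle=\sum_{\text{vertices}}\Delta(f_v)+\sum_{\text{edges}}\big[Q_a(f_v,f_{va})-\Delta(f_v)-\Delta(f_{va})\big].\tag{1}$$

*Proof.* Suppose (1) holds, and root the tree. The right side is $\Delta$ at the root, plus one term $Q_a(\text{parent},\text{child})-\Delta(\text{parent})\ge0$ for each edge.

Conversely, for a finite subtree $\tau$, let $A_\tau$ be the infimum of $\langle f,Af\rangle$ over finitely supported $f$ with prescribed values on $\tau$. Let $\Delta$ and $Q_a$ be these forms for a vertex and an edge. The branches leaving $\tau$ are minimized independently. So the bracket in (1) is the cross term of the edge, minus the contributions of the two branches that the edge determines. These cancel against the branch contributions in $\Delta$. This proves (1). It also shows that $A_\tau$ is the right side of (1) summed over $\tau$ only. ∎

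**Proposition 6.** *Given $p$, there is a system with $W\ge-1$, $J^2>1$ and spectral radius $\rho(S)\le1$, such that every good action satisfies (a).*

*Proof.* **Linearization.** For every self-adjoint $p_1$ there is a pencil that is nonnegative in exactly the same unitary representations. Indeed, if $g=g_1^{-1}g_2$ with $g_1,g_2$ shorter than $g$, then
$$Cg+C^*g^{-1}=1+C^*C-(g_1-Cg_2)^*(g_1-Cg_2).$$
Hence $p_1=A'-t^*t$, with $A'$ a pencil and $t$ a column of smaller degree. Pass to $\left(\begin{smallmatrix}A'&t^*\\t&1\end{smallmatrix}\right)$ and iterate.

Now $x\notin\operatorname{spec}\lambda(p)$ if and only if $\lambda((p-x)^2-\delta)\ge0$ for some $\delta>0$. Identity (1) amounts to finitely many linear equations. So Lemma 5 and the Tarski–Seidenberg theorem show that the spectrum is semialgebraic. It is therefore a finite disjoint union of intervals $[l_j,l_j']$, possibly points. Put $p_1=-\prod_j(p-l_j)(p-l_j')$, and let $A$ be its pencil. Then $\lambda(A)\ge0$, and (a) is equivalent to $\sigma^0(A)\ge0$.

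**The system.** Take $\Delta$ and $Q_a$ as constructed in Lemma 5. Let $\mathcal X$ be the quotient by $\ker\Delta$, with squared norm $\Delta$, and let $x(v)\in\mathcal X$ be the class of $f_v$. Then $x(vg)=\varrho(g)^{-1}x(v)$ for a unitary representation $\varrho$ of $K$.

Minimizing $Q_a$ over representatives gives a form $\tilde Q_a(x,y)$ on $\mathcal X\oplus\mathcal X$. Its minimum over $y$ is $|x|^2$, and its minimum over $x$ is $|y|^2$. It is therefore positive definite, with inverse
$$\begin{pmatrix}1&C_a\\C_a^*&1\end{pmatrix},\qquad\|C_a\|<1,\quad C_{\bar a}=C_a^*.$$
Put $V_a=\operatorname{ran}C_a$ and $(J^{-1})_{a\bar a}=C_a$. Then $J^2>1$. Let $\iota:\mathcal X\to V$ have the orthogonal projections as components, and put $(Tx)(v)=\iota x(v)$. By (1),
$$\langle f,Af\rangle\ge\langle x,(1-T^*(1+P)^{-1}T)x\rangle,$$
where $\langle x,x\rangle$ is summed over $K$-orbits. Define
$$W=TT^*-1=\sum_{g\in K}\iota\varrho(g)\iota^*g-1.$$
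Then $\overline W=0$ and $W\ge-1$. The maps $f\mapsto x$, $T$ and $T^*$ preserve zero sums. On zero-sum functions, the two Schur complements of $\left(\begin{smallmatrix}1+P&T\\T^*&1\end{smallmatrix}\right)$ give
$$n_-\big(1-T^*(1+P)^{-1}T\big)=n_-(P-W)-n_-(1+P).$$
Since $J^2>1$, we have $n_-(1+P)=n_-(P)$. So a good action has $\sigma^0(A)\ge0$.

**The spectral radius.** On the tree, $|x(v)|^2\le\langle f,Af\rangle$. Hence $x(v)=\Theta_v\lambda(A)^{1/2}f$ for a unique contraction $\Theta_v$ vanishing on $\ker\lambda(A)$. The $\Theta_v$ are left translates of $\Theta_1$.

Prescribe $x$ along a path. The infimum of $\langle f,Af\rangle$ is then the right side of (1) summed over the path, with $\tilde Q_a$ in place of $Q_a$. To see this, note that every vector of $\ker\Delta$ is the first component of a vector of $\ker Q_a\subseteq\ker\Delta\oplus\ker\Delta$. So optimal representatives can be chosen consistently, one edge after another.

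This infimum is the inverse of the Gram matrix of the $\Theta_v$ along the path. It is also the inverse covariance of a Gaussian Markov chain. Therefore, for reduced words,
$$\Theta_1\Theta_w^*=C_{a_1}\varrho(g_1)\cdots C_{a_\ell}\varrho(g_\ell),\qquad w=a_1g_1\cdots a_\ell g_\ell .$$
These are the products that occur in $S^\ell$, so $\operatorname{tr}S^\ell(1)\le|\mathcal A|\sum_w|\Theta_1\Theta_w^*|^2$.

In a finitely generated virtually free group, the square sum of a coefficient of the regular representation over the ball of radius $\ell$ grows at most polynomially in $\ell$. This is Haagerup's inequality [H, J]. Hence $\rho(S)\le1$. ∎

### 2.2 Decomposition

A subspace $U=\bigoplus_aU_a$ is *invariant* if it is preserved by every $J^{-1}W_g$. A system is *irreducible* if it has no proper nonzero invariant subspace. Call an irreducible system *subcritical* if $S(1)<1$. Call it *critical* if
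$$S(1)=1\quad\text{and}\quad\operatorname{tr}W^3=\operatorname{tr}J^2.$$

**Proposition 7.** *Given $p$, there is a direct sum of critical and subcritical irreducible systems for which every good action satisfies (a).*

*Proof.* Start with the system of Proposition 6. If $U$ is invariant, so is $(JU)^\perp$.

Suppose $U\ne0$ is invariant and $U\perp JU$. Compress $J$ and $W$ to $V'=(U\oplus JU)^\perp$. The inverse of the compression of $J$ is the compression of $J^{-1}$. The new maps $J^{-1}W_g$ are those induced on $(JU)^\perp/U$. So the three inequalities of Proposition 6 persist. Among functions with values in $U\oplus V'$, those with values in $U$ lie in the radical of the form $P-W$. Since $U\oplus V'$ has codimension $\dim U$, an action that is good for $V'$ is good for $V$.

We may therefore assume that there is no such $U$. Then $J$ is nondegenerate on every invariant subspace. So $V$ is a direct sum of minimal invariant subspaces $V^j$ that are orthogonal for both forms $J$ and $W$.

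Restrict $S$ to the matrices supported on $V^j$. If its spectral radius is less than $1$, put $\Omega=\sum_{\ell\ge0}S^\ell(1_{V^j})$, so that $S(\Omega)<\Omega$ on $V^j$. Otherwise, the Perron–Frobenius theorem for cones gives a nonzero $\Omega\ge0$ with $S(\Omega)=\Omega$. Its range is invariant, hence equal to $V^j$.

In the second case, put $R=\overline{W\Omega W}=J\Omega J$ and $Z=\Omega W-R$. Using $\overline W=0$, we get
$$0\le\operatorname{tr}\big((W+1)Z\Omega Z^*\big)=\operatorname{tr}(\Omega W)^3-\operatorname{tr}(R\Omega R)+\operatorname{tr}(\Omega R\Omega).$$
Hence
$$\operatorname{tr}(\Omega W)^3\ge\operatorname{tr}\big((J^2-1)\,\Omega R\Omega\big)>0.$$
The last inequality is strict because $J^2>1$ and $J$ is nondegenerate on $V^j$.

In both cases write $\Omega=\Theta\Theta^*$ with $\Theta$ block diagonal and injective, and take the system $(\Theta^*J\Theta,\Theta^*W\Theta)$. It has $S(1)<1$ in the first case. In the second case it has $S(1)=1$ and $\operatorname{tr}W^3>0$, and rescaling $\Omega$ gives $\operatorname{tr}W^3=\operatorname{tr}J^2$. These congruences preserve inertia. ∎

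## 3. Preparing the system

Let $(V,J_0,W_0)$ be the sum in Proposition 7, with map $S_0$. Adding a summand with $W=0$, we may assume $V\neq0$. From now on we regard $V$ as a real Euclidean space, and $\mathcal D$ consists of real-linear maps. This doubles all inertias and does not change which actions are good.

Let $1_{\rm c}$ be the projection onto the critical summands, and put $\omega(\alpha)=\operatorname{tr}(J_0^2\alpha)$. The map $S_0$ is completely positive and $S_0(1)\le1$, so it is a contraction in operator norm. Hence, as $t\downarrow0$,
$$t\big(1-(1-t)S_0\big)^{-1}=\Pi+O(t),\tag{2}$$
where $\Pi$ is the spectral projection onto $\mathcal N=\ker(S_0-1)$. Sums $\sum_E$ run over an orthonormal basis of $\mathcal D$ for the trace inner product.

**Lemma 8.** *The space $\mathcal N$ is a $*$-algebra with unit $1_{\rm c}$, and it commutes with $J_0$ and $W_0$. For $u\in\mathcal N$ and $\alpha\in\mathcal D$,*
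$$\operatorname{tr}(uW_0^3)=\omega(u),\qquad\omega(u\,\Pi\alpha)=\omega(u\alpha).$$
*There is a self-adjoint $H$ with $HV_a\subseteq V_{\bar a}$ such that*
$$\sum_E\Pi(E^*)\,\Pi(HEJ_0^{-1})=1_{\rm c}.\tag{3}$$

*Proof.* Let $u\in\mathcal N$. Since $S_0^\ell(1)\to1_{\rm c}$, we have $u=1_{\rm c}u1_{\rm c}$. On the critical part, $S_0$ is unital and preserves $\omega$. With $B=J_0^{-1}W_0$,
$$\overline{[u,B][u,B]^*}=S_0(uu^*)-uu^*.$$
Applying $\omega$ gives $[u,B]=0$. The same holds for $u^*$.

The complexification of $V$ is the sum of the original irreducible systems and their conjugates. By Schur's lemma, each nonzero block of $u$ is a multiple of a unitary intertwiner between two summands. Again by Schur's lemma, this unitary carries $(J,W)$ on one summand to $(sJ,sW)$ on the other, for some real $s\neq0$. The normalization $\operatorname{tr}W^3=\operatorname{tr}J^2$ forces $s=1$. So $u$ commutes with $J_0$ and $W_0$. Conversely, every element of $1_{\rm c}\mathcal D1_{\rm c}$ that commutes with them is fixed by $S_0$.

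The diagonal blocks of $u$ are scalars, which gives the first identity. The second follows from $\omega(uS_0\alpha)=\operatorname{tr}(uW_0\alpha W_0)=\omega(u\alpha)$.

Finally, $\omega$ is a faithful trace on $\mathcal N$. Let $(u_j)$ be an orthonormal basis of $\mathcal N$ for it. Then $\sum_ju_ju_j^*$ is central, positive and invertible in $\mathcal N$. Let $\zeta$ be its inverse, and put $H=\zeta J_0^{-1}$. Since $\Pi\alpha=\sum_ju_j\,\omega(u_j^*\alpha)$, the left side of (3) equals
$$\sum_{j,l}u_ju_l\sum_E\operatorname{tr}(J_0^2u_j^*E^*)\operatorname{tr}(u_l^*\zeta E)=\sum_{j,l}u_ju_l\,\omega(u_l^*\zeta u_j^*)=\sum_ju_j\zeta u_j^*=1_{\rm c}.\qquad∎$$

**Lemma 9.** *For small $b>0$ there is a pair $(J,W_*)=(J_0,W_0)+O(b)$ with the same good actions. It satisfies the definition of a system, except that*
$$\overline{W_*}=b^2\,1_{\rm c}\overline{W_0^3}+O(b^3).$$
*Its map $S_*$ satisfies $\|S_*\|\le1-b$.*

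*Proof.* We change only the critical part, so assume $1_{\rm c}=1$. In any representation, the self-adjoint matrix
$$P(1+bP)^{-1}-W_0(1+bW_0)^{-1}=(1+bP)^{-1}(P-W_0)(1+bW_0)^{-1}$$
has rank independent of $b$, and hence constant inertia. Since $P^2=J_0^2$, it equals $P'-W'$ for
$$J'=J_0(1-b^2J_0^2)^{-1},\qquad W'=W_0(1+bW_0)^{-1}+bJ_0^2(1-b^2J_0^2)^{-1}.$$
Expanding gives $\overline{W'}=b^2\overline{W_0^3}+O(b^3)$ and $S'(1)=1-2bv+O(b^2)$, where $v=J_0^{-1}\overline{W_0^3}J_0^{-1}$.

Lemma 8 gives $\Pi v=1$. So $v-1=S_0\beta-\beta$ for some self-adjoint $\beta\in\mathcal D$. Put $\Theta=1+b\beta$, $J=\Theta J'\Theta$ and $W_*=\Theta W'\Theta$. Then
$$S_*(1)=\Theta^{-1}S'(\Theta^2)\Theta^{-1}=1-2b+O(b^2).\qquad∎$$

It remains to construct an action of large girth that is good for $(J,W_*)$.

## 4. The pairing process

### 4.1 Exact identities

Fix a free action of $K$ on $n$ points. A *stub* of *type* $a$ is a pair $(v,a)$. To define an action of $\Gamma$, we must match the stubs of type $a$ with those of type $\bar a$.

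At time $m$, counting down from $n$, there are $m$ unmatched stubs of each type. Let $\mathcal H$ have one copy of $V_a$ for each unmatched stub of type $a$. Let $\mathcal H^0$ consist of the vectors that sum to zero on each type. Operators on $\mathcal H^0$ are extended by zero to $\mathcal H$. The *state* is a symmetric operator $W$ on $\mathcal H^0$. Initially it is $\sigma^0(W_*)$, which involves only the action of $K$.

A *move* $\mathbf i=(i_a)$ selects one stub of each type and matches $i_a$ with $i_{\bar a}$. Let $U:V\to\mathcal H^0$ be inclusion at these stubs followed by orthogonal projection. Then $U^*U=1-1/m$, and $PU=UJ$ for every completion of the matching. For an operator $Z$ on $\mathcal H^0$, write $Z_{\mathbf i}=U^*ZU=(Z_{i_ai_{a'}})$.

The next space $\mathcal H^0$ is the orthogonal complement of $\operatorname{ran}U$. Let $Q$ be the projection onto it, and define
$$w=W_{\mathbf i}+J/m,\qquad M=(J-w)^{-1},\qquad W'=Q(W+WUMU^*W)Q.$$
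The block of $P-W$ on $\operatorname{ran}U$ is $J-w$, and its Schur complement is $P'-W'$. So, whenever $w$ is small,
$$n_-(P-W)=\tfrac12\dim V+n_-(P'-W').\tag{4}$$
Since $1+W_{\mathbf i}M=(1-1/m)JM$, we also have
$$Q(W+WUMU^*W)=W+\Xi,\qquad\Xi=(WU-UJ)MU^*W.\tag{5}$$

A *field* $x$ assigns a symmetric matrix $x_k$ on $V_a$ to each unmatched stub $k$ of type $a$. Let $\bar x\in\mathcal D$ be its average on each type. Similarly, $\overline Z$ is the average of the diagonal blocks of $Z$. We follow the quantities
$$F_j(\alpha_1,\dots,\alpha_j)=\operatorname{tr}(\alpha_1W\cdots\alpha_jW),\qquad S(\alpha)=J^{-1}\overline{W\alpha W}J^{-1},$$
$$d_k=W_{kk},\qquad R_k=(W^2)_{kk},\qquad r_k=\operatorname{tr}R_k.$$
Norms of $F_j$ and $S$ are taken with respect to the operator norm on $\mathcal D$. Note that $F_2(\alpha,\beta)=m\operatorname{tr}(\beta JS(\alpha)J)$.

For $k\notin\mathbf i$, put
$$y_{k,a}(x)=W_{ki_a}J^{-1}x_{i_{\bar a}}J^{-1}W_{i_ak},\qquad y_k=\sum_ay_{k,a}.$$
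Define remainders $\xi^d,\xi^R$ and an auxiliary field $X$, initially zero, by
$$d_k'=d_k+y_k(d)+\xi_k^d,\qquad R_k'=R_k+y_k(R-J^2)+\xi^R_k,\qquad X_k'=X_k+y_k(X)+\xi_k^R.$$
For $k\in\mathbf i$ set $y_k=\xi_k=0$. Initially $R_k\le J^2$, and $y_k$ preserves order. So at all times
$$R_k\le J^2+X_k.\tag{6}$$

### 4.2 Parameters and regular states

Let $\epsilon>0$ be a sufficiently small absolute constant, and let $q\ge3/\epsilon$ be a fixed even integer. Put
$$L=\lceil n^\epsilon\rceil,\qquad\eta=1/\log n,\qquad b=1/\lceil n^{0.32}\rceil,$$
$$m_1=\lceil n^{0.75}\rceil,\qquad m_2=\lceil n^{0.675}\rceil,\qquad m_3=\lceil n^{0.339}\rceil.$$
*Stage I* consists of the times $m>m_2$, and *Stage II* of the times $m_3\le m\le m_2$. Put
$$\Lambda=n/m,\qquad\hat m=\max(m,m_2),\qquad\gamma=\begin{cases}\Lambda/\sqrt m&\text{in Stage I},\\n^{-0.005}&\text{in Stage II}.\end{cases}$$
The bias strength $\kappa=\kappa_m$ is zero outside the *window* $m_1<m\le2m_1$. In the window it is the constant determined by $\sum_m2\kappa_m/(mb)^2=1$, so $\kappa\asymp n^{0.11}$. Put $\theta=1+\kappa$. Then
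$$m^{-1/2}\le\gamma\le n^{-0.005},\qquad\kappa\gamma\lesssim n^{-0.015},\qquad\theta^4/m^2\lesssim n^{-0.003}/\hat m.\tag{7}$$
In Stage I we also have $\theta^2\le\Lambda$ and $\gamma\le n^{-0.0125}$.

The constants in $C$, $O(\cdot)$ and $\lesssim$ may depend on the system and on $q$. The symbols $\prec$ and $O_\prec$ allow an additional factor $L^{C_*}$, where $C_*$ is an absolute constant. In particular, $C_*$ does not depend on $q$, so this factor is beaten by each explicit power of $n$ below.

For a field $x$, put $\Phi(x)=\sum_k\varphi(x_k)$, where $\varphi(x)=\operatorname{tr}(x^2+x^q)$. A state is *regular* if the following hold.

- **(R1)** $\Phi(X)\le n^{-0.002}\min(m,m_2)$ and $\Phi(L^3d)\le L^9m/\hat m$.
- **(R2)** $\operatorname{tr}W^4\le L^7m\Lambda^2$ in Stage I, and $\operatorname{tr}W^2\le Lm^2/(nb)$ in Stage II.
- **(R3)** In Stage I: $\|S\|\le1$, $\|F_1\|\le\sqrt m$, $\|F_3\|\le Ln$ and $|\bar X|^2\le\gamma$.

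Until Section 6 the current state is assumed regular. Let $h_k$ be the maximum of $|(W\alpha W)_{\cdot k}|$ over $\alpha\in\mathcal D$ with $\|\alpha\|\le1$. By (6), (R1) and (R2),
$$r_k,\ |X_k|\le L,\qquad|d_k|\le L^{-2},\qquad\tfrac1m\sum_kr_k^q\lesssim1,\qquad\tfrac1m\sum_k|d_k|^2\le L^3/\hat m,\tag{8}$$
$$\|W\|^2\le|W^2|\prec m\gamma,\qquad h_k^2\prec m\gamma,\qquad\tfrac1m\sum_kh_k^2\prec m\gamma^2,\qquad\operatorname{tr}W^2\lesssim m^2/\hat m.\tag{9}$$

### 4.3 The distribution of a move

Choose $\ell_0\asymp\log n$ so that balls of radius $\ell_0$ in the tree have at most $L$ vertices. A move is *admissible* if, for all $a\ne a'$:

- $|W_{i_ai_{a'}}|\le L^{-2}/\theta$;
- $|W_{ki_a}||W_{ki_{a'}}|\le L^{-3}$ for all $k$;
- the vertices of $i_a$ and $i_{a'}$ are at distance more than $\ell_0$ in the current graph.

An admissible move has $|w|\lesssim L^{-2}$ and creates no cycle of length at most $\ell_0$.

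Let $\mathbb E$ denote the mean over independent uniform $i_a$, and let $\|\cdot\|_2$ be the corresponding $L^2$ norm. Put $Y=\operatorname{tr}(HW_{\mathbf i})$. Let $\widehat{\mathbb E}$ denote the mean under the probability density
$$\varpi\ \propto\ (1-\kappa Y)\,1_{\rm admissible}.$$

We have $\mathbb EY=0$. Conditionally on any one index, both $|W_{i_ai_{a'}}|^2$ and $\sum_k|W_{ki_a}|^2|W_{ki_{a'}}|^2$ have mean $O_\prec(1/m)$. Markov's inequality, together with $\kappa|Y|1_{\rm inadm}\le1_{\rm inadm}+\kappa^2Y^2$, gives
$$\mathbb E\big[(1+\kappa|Y|)1_{\rm inadm}\,\big|\,i_a\big]\prec\theta^2/m.\tag{10}$$
On admissible moves, $\kappa|Y|\lesssim L^{-2}$. So $\varpi$ is well defined, its normalizing constant is $1+O_\prec(\theta^2/m)$, and
$$0\le\varpi\le1+CL^{-2},\qquad\mathbb E\big[|\varpi-1|\,\big|\,i_a\big]\lesssim L^{-2},\qquad\|\varpi-1\|_2\prec\theta/\sqrt m.\tag{11}$$

A superscript $o$ denotes the part of a matrix on $V$ outside its diagonal blocks. Put $s=|w|+1/m$ and $s_a=|w-d_{i_a}|+1/m$, where $d_{i_a}$ sits in the $(a,a)$ block. Then
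$$\|w^o\|_2\lesssim m^{-1/2},\qquad\mathbb Es^2\lesssim L^3/m,\qquad\mathbb E[s_a^2\mid i_a]\lesssim L^3/m.$$
On admissible moves, $M=J^{-1}+J^{-1}wJ^{-1}+O(s^2)$. The matrices $(J-d_{i_a})^{-1}$ and $J^{-1}$ have the same $a$-th block row and column. Expanding around the former gives
$$|(M-J^{-1})_{aa'}|\lesssim\min(s_a,s_{a'}),\qquad M_{aa}=J^{-1}d_{i_{\bar a}}J^{-1}+O(s_a^2).\tag{12}$$

**Lemma 10.** *For every operator $Z$ on $\mathcal H^0$,*
$$\widehat{\mathbb E}\operatorname{tr}(J^{-1}Z_{\mathbf i})=-\frac{2\kappa'}{m^2}\sum_E\operatorname{tr}(E^*WHEJ^{-1}Z)+O_\prec\Big(\frac{\theta^2\|Z\|_1}{m^2}\Big),$$
*where $\kappa'=\kappa(1+O_\prec(\theta^2/m))$. Moreover,*
$$\widehat{\mathbb E}\,|\operatorname{tr}((M-J^{-1})Z_{\mathbf i})|\prec m^{-3/2}\|Z\|_1,\qquad\widehat{\mathbb E}\,|\operatorname{tr}(MZ_{\mathbf i})|^2\prec m^{-2}|Z|^2.$$

*Proof.* Both $Y$ and $\operatorname{tr}(J^{-1}Z_{\mathbf i})$ are sums of independent mean-zero terms, one for each pair $\{a,\bar a\}$. Since $W$ and $H$ are symmetric,
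$$\mathbb E[Y\operatorname{tr}(J^{-1}Z_{\mathbf i})]=2\sum_a\mathbb E\big[\operatorname{tr}(W_{i_ai_{\bar a}}H)\operatorname{tr}(J^{-1}Z_{i_{\bar a}i_a})\big].$$
The identity $\operatorname{tr}A\operatorname{tr}B=\sum_E\operatorname{tr}(AEBE^*)$ on $V_a$ now gives the main term.

Next suppose $\chi,\chi'\ge0$ satisfy $\mathbb E[\chi\mid i_a]\le\mu$ and $\mathbb E[\chi'\mid i_{a'}]\le\mu$. Then
$$\mathbb E\big[\min(\chi,\chi')\,|Z_{i_ai_{a'}}|\big]\le\mu\|Z\|_1/m.$$
For $Z$ of rank one this is Cauchy–Schwarz, and the singular value decomposition gives the general case. Applying it with (10) and with (12) gives the two trace-norm bounds. For the last bound, use $\mathbb E|Z_{\mathbf i}^o|^2\le|Z|^2/m^2$ and $\mathbb E[s_a^2|Z_{i_ai_a}|^2]\prec|Z|^2/m^2$. ∎

## 5. One-step estimates

Write $\delta$ for the change in a quantity during one move.

### 5.1 Traces

**Lemma 11.** *In Stage I, for arguments of norm at most $1$,*
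$$\widehat{\mathbb E}\,\delta F_1(\alpha)=\frac1mF_1(S\alpha-\alpha)-\frac{2\kappa}{m^2}\sum_EF_3(E^*,HEJ^{-1},\alpha)+O_\prec(\Lambda/m),\tag{13}$$
$$\widehat{\mathbb E}\,\delta(mS)=S^2-2S+O_\prec(\gamma),\tag{14}$$
$$\widehat{\mathbb E}\,\delta F_3=\frac1m\sum_{l=1}^3F_3\circ(S-1)_l+O_\prec(\Lambda\gamma^{1/2}).\tag{15}$$
*Here $(S-1)_l$ acts on the $l$-th argument. The second moments of these three increments are $O_\prec(\gamma^2)$, $O_\prec(\Lambda^2)$ and $O_\prec(\Lambda^4)$, respectively. Furthermore,*
$$\widehat{\mathbb E}\,\delta\operatorname{tr}W^4\le\frac\eta m\operatorname{tr}W^4+CL^6\Lambda^2\qquad\text{in Stage I},\tag{16}$$
$$\widehat{\mathbb E}\,\delta\operatorname{tr}W^2\le\frac{\eta-2}m\operatorname{tr}W^2+\frac{CL^3}{m_2}\qquad\text{in Stage II}.\tag{17}$$

*Proof.* Since $Q$ commutes with $\mathcal D$, identity (5) shows that the new $F_j$ is obtained by substituting $W+\Xi$ for $W$. A term containing $l\ge1$ copies of $\Xi$ is the trace of a product of $l$ factors of the form
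$$M\big[(W\alpha\cdots W\alpha'W)_{\mathbf i}-(W\alpha\cdots W\alpha')_{\mathbf i}\,J\big].$$
The arguments of $F_j$ are divided cyclically among these factors.

Let $Z$ be a word with $j$ letters $W$ and bounded coefficients from $\mathcal D$. In Stage I, (8), (9) and Hölder's inequality give:

- $\|Z\|_1\prec m\Lambda^{j-2}$ for $j=2,3,4$, and $|Z|\prec(m\gamma)^{j/2}$ for $j\ge2$;
- $\|Z_{\mathbf i}\|_2\prec m^{-1/2}$ for $j=1$;
- $|Z_{\mathbf i}|\lesssim L$ and $\|Z^o_{\mathbf i}\|_2\prec\gamma$ for $j=2$;
- $\|Z_{\mathbf i}\|_2\prec\Lambda$ for $j=3$, because $|Z_{kl}|\lesssim r_k^{1/2}h_l$.

In $\delta F_j$, call the terms $\operatorname{tr}(MZ_{\mathbf i})$ with $j+1$ letters *leading*. By Lemma 10 their root mean square is $O_\prec((m\gamma)^{(j+1)/2}/m)$. The other terms have root mean square $O_\prec(m^{-1/2})$ for $j=1$, and $O_\prec(\Lambda^{j-2})$ for $j=2,3$. This proves the second-moment bounds.

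*Proof of (13).* With $Z=W\alpha W$,
$$\delta F_1(\alpha)=\operatorname{tr}(J^{-1}Z_{\mathbf i})+\operatorname{tr}(J^{-1}wJ^{-1}Z_{\mathbf i})-\operatorname{tr}(W_{\mathbf i}\alpha)+O_\prec(s^2).$$
Lemma 10 handles the first term. In the next two, replacing $\widehat{\mathbb E}$ by $\mathbb E$ costs $O_\prec(\theta/m)$. Their diagonal blocks contribute $F_1(S\alpha-\alpha)/m$, by independence. Their off-diagonal blocks contribute $O_\prec(m^{-1/2}\gamma)=O_\prec(\Lambda/m)$.

*Proof of (14) and (15).* By Lemma 10, the leading terms have mean $O_\prec(\gamma+\kappa\gamma^2)$ for $j=2$, and $O_\prec(\Lambda\gamma+\kappa\gamma^2\|W\|)$ for $j=3$. By (7) these are within the stated errors.

In the other terms, replace $M$ by $J^{-1}$ and $\widehat{\mathbb E}$ by $\mathbb E$. Then delete the one-letter words and the off-diagonal parts of the two-letter words. Each change costs $O_\prec(\gamma\Lambda^{j-2})$. A product of block-diagonal matrices with an odd number of factors $J^{\pm1}$ has trace zero. What remains is $-jF_j/m$ from the terms with one $\Xi$, together with the terms with two. By independence, the latter give $F_2(S\alpha,\beta)/m$ for $j=2$, and $\sum_lF_3\circ S_l/m$ for $j=3$.

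*Proof of (16).* Let $\chi^2=1+\operatorname{tr}(W^4)_{\mathbf i}$. Then $|(W^3)_{\mathbf i}|\lesssim L^{1/2}\chi$ and $|(W^4)_{\mathbf i}|\le\chi^2$. Since $|w|\lesssim L^{-2}$, the expansion reads
$$\begin{aligned}\delta\operatorname{tr}W^4={}&4\operatorname{tr}(M(W^5)_{\mathbf i})-4\operatorname{tr}(W^4)_{\mathbf i}+4\operatorname{tr}\big(J^{-1}(W^2)_{\mathbf i}J^{-1}(W^4)_{\mathbf i}\big)\\&+2\operatorname{tr}\big((J^{-1}(W^3)_{\mathbf i})^2\big)+O(\chi^2/L+L^6).\end{aligned}$$
By Lemma 10, the first term has mean $O_\prec(\gamma^{1/2}+\kappa\gamma)\operatorname{tr}W^4/m$. The next three are $O(L\chi^2)$, so by (11) passing to $\mathbb E$ costs $O(\mathbb E\chi^2/L)$. Their off-diagonal blocks contribute $O_\prec(\gamma)\operatorname{tr}W^4/m$. Their diagonal blocks contribute
$$4\operatorname{tr}\big((S(1)-1)\overline{W^4}\big)+O(\|F_3\|^2/m^2)\le CL^2\Lambda^2.$$

*Proof of (17).* Here
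$$\delta\operatorname{tr}W^2=2\operatorname{tr}(M(W^3)_{\mathbf i})-(2+O(1/L))\operatorname{tr}(W^2)_{\mathbf i}+\operatorname{tr}\big((J^{-1}(W^2)_{\mathbf i})^2\big)+O(|W_{\mathbf i}|^2).$$
The first term has mean $O_\prec(\gamma^{1/2})\operatorname{tr}W^2/m$. The second is handled by (11). The third has mean $O((\operatorname{tr}W^2/m)^2)$, and $\operatorname{tr}W^2/m\prec\gamma$. The last has mean $O(\operatorname{tr}W^2/m^2+L^3/m_2)$. ∎

### 5.2 Diagonal entries and rows

Let $(x,\xi)$ be either $(L^3d,L^3\xi^d)$ or $(X,\xi^R)$, so that $x_k'=x_k+y_k(x)+\xi_k$. In both cases $|x_k|\le L$ and $z:=\Phi(x)/m\le n^{-0.002}$. We measure the remainder by
$$g_k=m|\widehat{\mathbb E}\xi_k|,\qquad N_k(y)=|y|^2(1+|x_k|)^{q-2}+|y|^q,\qquad\nu=\frac1m\sum_k(g_k^2+g_k^q)+\sum_k\widehat{\mathbb E}N_k(\xi_k).$$

**Lemma 12.** *For $x=L^3d$ we have $\nu\lesssim L^7/\hat m$. For $x=X$ we have $\nu\prec\gamma+\sqrt{\gamma z}$. In Stage I, the matrix $\tilde X=J^{-1}\bar XJ^{-1}$ satisfies*
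$$\widehat{\mathbb E}\,\delta(m\tilde X)=S\tilde X-\tilde X+O_\prec(\gamma),\qquad\widehat{\mathbb E}\,|\delta(m\tilde X)|^2\prec\Lambda^2.\tag{18}$$

*Proof.* Fix $k\notin\mathbf i$. Let $u$ and $v$ be the block columns with entries $u_a=W_{i_ak}$ and $v_a=(W^2)_{i_ak}$. Put $\pi=\sum_{a\ne a'}|u_a||u_{a'}|$. Then
$$\mathbb E|u_a|^2\le r_k/m,\qquad\mathbb E|v_a|^2\le h_k^2/m,\qquad\|\pi\|_2\lesssim r_k/m,$$
and $\pi\lesssim L^{-3}$ on admissible moves.

Let $\mathbf e_k$ be the inclusion at $k$. Up to vectors that are constant on each type, $Q\mathbf e_k=\mathbf e_k+U\tau$ with $|\tau|\lesssim1/m$. By (5),
$$d_k'=d_k+u^*Mu+O(|u|/m+m^{-2}),$$
$$R_k'=G^*G+O\big(L(|u|+|v|)/m+Lm^{-2}\big),\qquad G=W\mathbf e_k+(WU-UJ)Mu.$$
Expanding $M$ and using (12), we get
$$\xi_k^d=u^*J^{-1}u+O\Big(\sum_as_a^2|u_a|^2+(|w^o|+s^2)\pi+\frac{|u|}m+\frac1{m^2}\Big),\tag{19}$$
$$\xi_k^R=v^*Mu+u^*Mv+O\Big(L\sum_as_a|u_a|^2+\big(|(W^2)^o_{\mathbf i}|+Ls\big)\pi+\frac{L(|u|+|v|)}m+\frac L{m^2}\Big).\tag{20}$$

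The entries of the main terms are covered by Lemma 10, with $Z$ of rank one. In (19), $\|Z\|_1\le r_k$ and the bias term is $O(\kappa r_k^{1/2}h_k/m^2)$. In (20), $\|Z\|_1\le r_k^{1/2}h_k$ and the bias term is $O(\kappa h_k^2/m^2)$. The excluded event $k\in\mathbf i$ has probability $1/m$. By Cauchy–Schwarz and (12), excluding it changes the two means by $O(r_km^{-3/2})$ and $O_\prec(h_km^{-3/2})$.

*The diagonal field.* On admissible moves, $|\xi_k^d|\lesssim L^{-3}$ and $s,s_a\lesssim L^{-2}$. Taking first and second moments in (19) gives
$$(m|\widehat{\mathbb E}\xi_k^d|)^2\lesssim\frac{Lr_k}m+O_\prec\Big(\frac{\theta^4+\kappa^2h_k^2}{m^2}\Big),\qquad m\widehat{\mathbb E}|\xi^d_k|^2\lesssim\frac{Lr_k}m+\frac1{m^3}.$$
Thus $g_k$ and $\xi_k$ are bounded, and their $q$-th powers are controlled by their squares. Summing over $k$ with (7), (9) and (R1) gives $\nu\lesssim L^7/\hat m$.

*The row field.* From (20),
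$$g_k\prec\gamma+h_k/\sqrt m+\kappa h_k^2/m,\qquad\widehat{\mathbb E}|\xi_k^R|^2\prec\gamma/m.$$
By (7) and (9), $g_k\le1$ and $\frac1m\sum_kg_k\prec\gamma$. This bounds every part of $\nu$ except $\sum_k\widehat{\mathbb E}|\xi_k^R|^q$.

All terms in (20) are $O(1)$, except $v_a^*M_{aa'}u_{a'}$ with $a\ne a'$ and their transposes. For these, put $\chi=|v_a|^2/r_k$; we may assume $r_k>0$. Then $\chi\le r_{i_a}\lesssim1+|X_{i_a}|$ and $\mathbb E\chi\le\|W\|^2/m\prec\gamma$. Therefore
$$\mathbb E\chi^{q/2}\lesssim\mathbb E\chi+\mathbb E\big[\chi^{1/2}|X_{i_a}|^{(q-1)/2}\big]\prec\gamma+\sqrt{\gamma z}.$$
By independence and (8),
$$\sum_k\mathbb E|v_a|^q|u_{a'}|^q\le\frac1m\sum_kr_k^q\,\mathbb E\chi^{q/2}\prec\gamma+\sqrt{\gamma z}.$$
No power of $L$ depending on $q$ has been used.

*The mean.* We have
$$\delta(m\bar X)=-\sum_aX_{i_a}+\sum_ky_k(X)+\sum_k\xi_k^R.$$
The first two sums are $O_\prec(1)$. By independence and (11), their mean is $J(S\tilde X-\tilde X)J+O_\prec(\gamma)$. The last sum has mean $O_\prec(\gamma)$, and by (20) its size is $O_\prec(1+\sum_ah_{i_a})$. This gives (18). ∎

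In the next lemma the coefficient of $z$ must be sharp. A constant loss would accumulate to a power of $n$.

**Lemma 13.** *For either field,*
$$\widehat{\mathbb E}\,\delta\Phi(x)\le C\eta z+C\eta^{-q}\big(\nu+1/\hat m+|\bar x|^2\big)\qquad\text{in Stage I},$$
$$\widehat{\mathbb E}\,\delta\Phi(x)\le-z+C\eta z+C\eta^{-q}\big(\nu+1/\hat m\big)\qquad\text{in Stage II}.$$

*Proof.* By (11), deleting the chosen stubs contributes at most $-(1-CL^{-2})z$.

For each remaining $k$, at most one type $a$ has $|W_{ki_a}|>L^{-3/2}$. Let $A_k=y_{k,a}(x)$ for this type, or $A_k=0$ if there is none. Put $B_k=\delta x_k-A_k$. Expanding the polynomial $\varphi$ and applying Young's inequality gives
$$\begin{aligned}\delta\varphi(x_k)\le{}&D\varphi(x_k)[y_k+\xi_k]+\varphi(A_k)\\&+C\sum_{l=2}^{q-1}|x_k|^{q-l}|A_k|^l+C\eta N_k(A_k)+C\eta^{-q}N_k(B_k).\end{aligned}\tag{21}$$

*The second line of (21).* For $l\ge2$ and $j+l\le q$, independence, (8) and Hölder's inequality give
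$$\sum_k\mathbb E|x_k|^j|y_{k,a}|^l\lesssim\frac zm\sum_k|x_k|^jr_k^l\lesssim z^{1+j/q}.$$
Restricting to $|W_{ki_a}|\le L^{-3/2}$ gains a factor $L^{-3}$. So the second line contributes at most $C\eta z+C\eta^{-q}\nu$.

*The term $\varphi(A_k)$.* The matrices $y_{k,a}$ are diagonal blocks of $W_{\cdot i_a}J^{-1}x_{i_{\bar a}}J^{-1}W_{i_a\cdot}$. Passing to diagonal blocks does not increase Schatten norms. So, with $\rho_i=\|J^{-1}R_iJ^{-1}\|$,
$$\sum_k\varphi(A_k)\le\sum_a\max(\rho_{i_a}^2,\rho_{i_a}^q)\,\varphi(x_{i_{\bar a}}).$$
The two factors are independent under $\mathbb E$. By (6) and (R1), the first has mean at most $1+Cn^{-0.001}$. In Stage II its mean is $O(n^{-0.002})$, because $r_i^2+r_i^q\lesssim r_i+\varphi(X_i)$. This term therefore contributes at most $(1+\eta)z$ in Stage I and $\eta z$ in Stage II.

*The linear term.* We have $|D\varphi(x_k)|\lesssim|x_k|+|x_k|^{q-1}$. By Young's inequality, $\xi_k$ contributes at most $C\eta z+C\eta^{-q}\nu$. For $y_k$, we have
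$$m|\widehat{\mathbb E}y_k|\lesssim r_k|\bar x|+L^{-1}\sqrt z+O_\prec(\theta^2/m).$$
Here the first term bounds the mean under $\mathbb E$ with no moves excluded. The others account for the density, for inadmissible moves and for the event $k\in\mathbf i$, using (8) and (10). By (7), those two terms contribute at most $C\eta z+C\eta^{-1}/\hat m$.

By Hölder's inequality, the first term contributes at most $C\sqrt z\,|\bar x|\,(\frac1m\sum_kr_k^q)^{1/q}$. In Stage I this is at most $C\eta z+C\eta^{-1}|\bar x|^2$. In Stage II it is at most $\eta z$, since $|\bar x|\lesssim\sqrt z$ and $\frac1m\sum_kr_k^q\lesssim n^{-0.002}$. ∎

## 6. Proof of Theorem 1

### 6.1 The choice of moves

Consider the four quantities $F_1$, $mS$, $m\tilde X$ and $F_3$. For each, let $\mathcal M$ be the sum over past moves of its increment minus the $\widehat{\mathbb E}$-mean of that increment. Assign them the respective scales
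$$\mu=n^{0.001}\Lambda,\qquad n^{0.001}m\gamma,\qquad n^{0.001}m\gamma,\qquad n^{1.001}\gamma.$$
These scales increase during Stage I.

Let $\Psi$ be the sum of the three ratios of left side to right side in (R1) and (R2). In Stage I, add the four terms $|\mathcal M|^2/\mu^2$. **At each step, choose an admissible move that minimizes the new value of $\Psi$.** On arrival at $m_2$, evaluate $\Psi$ by the Stage I formulas, and then switch to those of Stage II.

Lemmas 11–13 show that from a regular state
$$\widehat{\mathbb E}\Psi'\le(1+C\eta/m)\Psi+L^{-1/2}/m.\tag{22}$$
Indeed, the additive contributions, multiplied by $m$, are:

- $O_\prec(n^{-0.002})$ for each $\mathcal M$;
- $O_\prec(n^{-0.003})$ for $\Phi(X)$, after splitting $\sqrt{\gamma z}$ by Young's inequality;
- $O(\eta^{-q}L^{-2})$ for $\Phi(L^3d)$;
- $O(1/L)$ for the trace in (R2).

In Stage II the right sides of (R1) and (R2) shrink like $m$ and $m^2$. This is matched by the negative drifts in Lemma 13 and (17).

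Initially $X=0$, $d_k=O(b^2)$ and $\operatorname{tr}W^4\lesssim n$, so $\Psi\lesssim1/L$. We show below that the switch at $m_2$ adds $O(1/L)$. Since $\sum_m\eta/m\lesssim1$, inequality (22) gives $\Psi\lesssim L^{-1/2}\log n<1$ as long as all earlier states were regular. This yields (R1), (R2) and $|\mathcal M|\le\mu$. To close the induction, we must deduce (R3).

### 6.2 Verification of (R3)

We use a simple comparison. Suppose that
$$\mathbf x_{m-1}=(1+A_m)\mathbf x_m+\mathbf y_m+\delta\mathcal M,\qquad\|1+A_m\|\le1,\quad\|A_m\|\lesssim1/m.$$
If $m\|\mathbf y_m\|$ and $|\mathcal M|$ have so far been $O(\mu')$, then
$$\|\mathbf x_m\|\lesssim\|\mathbf x_n\|+\mu'\log n.\tag{23}$$
This follows by applying the recursion to $\mathbf x-\mathcal M$.

Put $t=m/n$, $\Pi_m=t(1-(1-t)S_*)^{-1}$ and $S^\flat=S_*\Pi_m$. Then
$$\|\Pi_m\|\le1,\qquad\|S^\flat\|\le\frac t{t+b},\qquad\delta\Pi_m=\frac1m(S^\flat-1)\Pi_m+O(m^{-2}).$$

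**The map $S$.** The sequence $mS^\flat$ satisfies (14) with error $O(1/m)$. For $\mathbf x=m(S-S^\flat)$, the linear part of the recursion is
$$\mathbf x\mapsto(1-2/m)\mathbf x+(S\mathbf x+\mathbf xS^\flat)/m.$$
This is a contraction, because $\|S\|\le1$ at earlier times. Initially $\mathbf x=O(1)$. By (23),
$$\|S-S^\flat\|\le n^{0.002}\gamma.\tag{24}$$
For $m\ge m_2$ the right side is $o(\min(1,b/t))$. Hence $\|S\|\le1$.

At $m_2$, (24) gives $\|S\|\lesssim n^{-0.005}$. Thus $\operatorname{tr}W^2\lesssim m_2^2/(nb)$, and the switch adds $O(1/L)$ to $\Psi$, as claimed.

**The mean of $X$.** By (18) and (23), $|\bar X|\le n^{0.002}\gamma$. Hence $|\bar X|^2\le\gamma$.

**The form $F_3$.** Let $F_j^{\rm in}$ denote the initial forms. Compare $F_3$ with $F_3^{\rm in}\circ\Pi_m^{\otimes3}$. The linear part of (15) is a contraction, so (23) and (24) give
$$\|F_3-F_3^{\rm in}\circ\Pi_m^{\otimes3}\|\le n^{1.002}\gamma^{1/2}.$$
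In particular $\|F_3\|\lesssim n$.

In the window, $t\asymp n^{-0.25}$ and $\gamma\asymp n^{-0.125}$. By (2) and the resolvent identity, $\Pi_m=\Pi+O(t+b/t)=\Pi+O(n^{-0.07})$ there. Lemma 8 then gives
$$F_3(\alpha_1,\alpha_2,\alpha_3)=n\big[\omega(\Pi\alpha_1\,\Pi\alpha_2\,\Pi\alpha_3)+O(n^{-0.06})\big].$$
By (3), the bias term in (13) is therefore
$$-\frac{2\kappa n}{m^2}\big[\omega(\Pi\alpha)+O(n^{-0.06})\big].\tag{25}$$

**The form $F_1$.** This is where the bias is needed. By Lemmas 8 and 9, $\|F_1^{\rm in}\|\lesssim nb^2\asymp n^{0.36}$, and in the window
$$F_1^{\rm in}(\Pi_m\alpha)=nb^2\big[\omega(\Pi\alpha)+O(n^{-0.06})\big].\tag{26}$$
Put $\psi_m=\sum_{m'\le m}2\kappa_{m'}/(m'b)^2$. This equals $1$ before the window and $0$ after it. Compare $F_1$ with $\psi_mF_1^{\rm in}\circ\Pi_m$.

By (25) and (26), the decrease of $\psi_m$ matches the bias up to $O(n^{0.30}/m)$ per step. While $\psi_m\neq0$, replacing $S^\flat$ by $S$ costs $O(n^{0.24}/m)$ per step, by (24). The error in (13) and the term $\mathcal M$ fit within the scale $n^{0.001}\Lambda\le n^{0.326}$. So (23) gives
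$$\|F_1-\psi_mF_1^{\rm in}\circ\Pi_m\|\le n^{0.33}.$$
For $m>m_1$, we get $\|F_1\|\lesssim n^{0.36}$, while $\sqrt m\ge n^{0.375}$. For $m_2\le m\le m_1$, we get $\|F_1\|\le n^{0.33}$, while $\sqrt m\ge n^{0.3375}$. This proves (R3) and completes the induction.

### 6.3 Completing the matching

At time $m_3$, (R2) gives $\|W\|^2\lesssim Ln^{-0.002}=o(1)$. So $P-W$ has the inertia of $P$ for *every* matching of the remaining stubs. By (4), every completion is good. Lemma 9 and Proposition 7 now give (a).

For (b) we use the switching argument of Erdős and Sachs [ES]. Choose a completion of maximal girth, and subject to this, with the fewest shortest cycles. Suppose its girth is at most $\ell_0$. A shortest cycle then contains one of the final edges. Since $m_3\gg L$, another final edge of the same type lies at distance more than $\ell_0$ from it. Exchange their endpoints.

This destroys a shortest cycle. Every new cycle either has length more than $\ell_0$ or joins two old cycles. This contradicts the choice of completion. So the girth exceeds $\ell_0$, which proves (b).

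### 6.4 Running time

Suppose $p$ has algebraic coefficients. Then the spectral endpoints in Proposition 6 are algebraic. The remaining data of Sections 2 and 3 need only satisfy finitely many semialgebraic conditions over the real algebraic numbers. By Tarski–Seidenberg, they can be chosen in one real number field, fixed independently of $n$.

The parameters $b$ and $\kappa$ are rational. There are fewer than $n$ steps, each with at most $n^{|\mathcal A|}$ candidate moves. Each state is obtained as a Schur complement of a matrix with entries of polynomial bit length, so its own entries have polynomial bit length. The recursions for $X$ and $\mathcal M$ are linear in their previous values, and add polynomially many bits per step.

Admissibility and the means $\widehat{\mathbb E}$ can therefore be computed exactly in polynomial time. It suffices to minimize $\Psi$ to within $n^{-2}$. Finally, the switchings of Section 6.3 can be applied repeatedly to an arbitrary completion. They terminate in polynomial time, since any completion has only polynomially many cycles of length at most $\ell_0$. This completes the proof of Theorem 1. ∎
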